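\documentclass[twoside,11pt,reqno]{amsart}

\usepackage{amssymb}

\newcommand{\Mad}{\mathbf{Mad}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\ba}{\boldsymbol{\alpha}}

\newtheorem{theo}{\sc Theorem}[section]
\newtheorem{lemm}[theo]{\sc Lemma}
\newtheorem{coro}[theo]{\sc Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{\sc Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The inhomogeneous Littlewood problem]{The inhomogeneous Littlewood problem, rational hyperplanes, and diagonal orbits}
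\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The inhomogeneous Littlewood problem asks whether $\liminf q\|q\alpha-\gamma\|\|q\beta-\delta\|=0$ for all $\gamma,\delta$ as soon as $1,\alpha,\beta$ are linearly independent over $\QQ$. We show that the answer is no. Counterexamples with algebraically independent coordinates exist in every dimension and for every shift without an integer coordinate. We also give explicit counterexamples, matrices with a set of bad shifts of full dimension, and algebraically generic lattices whose orbits under the full diagonal group have non-homogeneous closure.
\end{abstract}

\maketitle

\section{Introduction}\label{secIntro}

Write $\|x\|$ for the distance from $x\in\RR$ to the nearest integer. A real $m\times n$ matrix $A\in M_{m,n}(\RR)$ and a vector $\bb\in\RR^m$ define a system $A\bq-\bb$ of $m$ affine forms in $n$ variables. We call the system \textit{multiplicatively badly approximable} if
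\[
 \inf_{\bq\in\ZZ^n\setminus\{\mathbf 0\}}\ \prod_{j=1}^n\max(|q_j|,1)\prod_{i=1}^m\|(A\bq)_i-b_i\|>0 .
\]
For fixed $\bb$, the matrices $A$ with this property form the set $\Mad^{\bb}(m,n)$. For fixed $A$, the vectors $\bb$ with this property form the set $\Mad_A(m,n)$.

Littlewood's conjecture says that $\Mad^{\mathbf 0}(2,1)$ is empty. Einsiedler, Katok, and Lindenstrauss~\cite{EKL} proved that this set has Hausdorff dimension zero.

The inhomogeneous question goes back to Cassels~\cite{Ca}, who asked whether any pair $(\alpha,\beta)$ satisfies
\begin{equation}\label{eqCassels}
 \liminf_{|q|\to\infty}|q|\,\|q\alpha-\gamma\|\,\|q\beta-\delta\|=0\qquad\text{for all }\gamma,\delta\in\RR .
\end{equation}
Shapira~\cite{Sha} proved that \eqref{eqCassels} holds for almost every pair, and whenever $1,\alpha,\beta$ span a totally real cubic field. Gorodnik and Vishe~\cite{GV} made the first of these results quantitative. In the opposite direction, Shapira showed that \eqref{eqCassels} fails whenever $1,\alpha,\beta$ are linearly dependent over $\QQ$. The \textit{inhomogeneous Littlewood problem}, stated in Bugeaud's survey~\cite{Bu}, asks whether this is the only obstruction: does \eqref{eqCassels} hold whenever $1,\alpha,\beta$ are linearly independent over $\QQ$?\footnote{The problem is also posed with $q\to+\infty$. Our lower bounds hold for both signs of $q$, so they settle either version.}

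Uniform variants of Littlewood's problem, which ask for a good approximation below every large bound, have recently been studied in~\cite{NWY} and, inhomogeneously, in~\cite{Sc}. To refute such a variant one needs a lower bound only along a sequence of heights. To refute \eqref{eqCassels} one needs it at all heights, and to our knowledge the dependent pairs were the only known examples. In this paper we answer the inhomogeneous Littlewood problem in the negative, in every dimension.

\subsection{Statement of results}

In our first result the shift is prescribed.

\begin{theo}\label{thmShift}
Let $m\geq2$, and suppose that no coordinate of $\bb\in\RR^m$ is an integer. Then every nonempty open subset of $\RR^m$ contains uncountably many vectors $\ba$ whose coordinates are algebraically independent over $\QQ$ and for which
\[
 \inf_{q\in\ZZ\setminus\{0\}}|q|\prod_{i=1}^m\|q\alpha_i-b_i\|>0 .
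\]
\end{theo}

The second result gives explicit examples. It shows that Littlewood's conjecture becomes false, even for independent numbers, when the multiples of one integer are removed from the denominators.

\begin{theo}\label{thmExplicit}
Let $m\geq2$, and let $Q_1,Q_2,\ldots\geq2$ be integers such that $Q_r^3$ divides $Q_{r+1}$ for all $r$. Put
\[
 \alpha_i=\sum_{r\equiv i \bmod m}\frac1{Q_r}\qquad(1\leq i\leq m).
\]
Then $1,\alpha_1,\ldots,\alpha_m$ are linearly independent over $\QQ$, and
\[
 \inf_{q\in\ZZ\setminus d\ZZ}|q|\prod_{i=1}^m\|q\alpha_i\|>0
\]
for every $d\geq2$ which divides some $Q_r$. The vectors $\ba$ obtained with $Q_1=2$ form a set of positive Hausdorff dimension.
\end{theo}

The proof gives explicit constants, for instance the following.

\begin{coro}\label{corExample}
Let $\alpha=\sum_{r\geq0}2^{-9^r}$ and $\beta=\sum_{r\geq0}8^{-9^r}$. Then $1,\alpha,\beta$ are linearly independent over $\QQ$, and
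\[
 |q|\,\|q\alpha\|\,\|q\beta\|>\tfrac1{17}\qquad\text{for every odd }q .
\]
Hence $|q|\,\|2q\alpha+\alpha\|\,\|2q\beta+\beta\|>\frac1{51}$ for all $q\neq0$, and the pair $(2\alpha,2\beta)$ does not satisfy \eqref{eqCassels}.
\end{coro}

\begin{rema}\label{remDioph}
If $r!$ divides $Q_r$ for all $r$, then one vector $\ba$ serves for every $d\geq 2$. On the other hand, the examples need not be of Liouville type. If $Q_{r+1}\leq Q_r^5$ for all $r$, as in Corollary~\ref{corExample}, then there are $c,C>0$ with $\|\bh\cdot\ba\|\geq c\,(\max_i|h_i|)^{-C}$ for all nonzero $\bh\in\ZZ^m$.
\end{rema}

Next we fix the matrix. For approximation in the supremum norm, the badly approximable shifts of any matrix form a set of full Hausdorff dimension~\cite{BHKV}, and Einsiedler and Tseng~\cite{ET} proved that this set is winning. By Shapira's theorem, $\Mad_A(2,1)$ is empty for almost every $A$. Nevertheless, full dimension occurs for matrices with no algebraic structure.

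\begin{theo}\label{thmMatrix}
Let $m,n\geq1$. Every nonempty open subset of $M_{m,n}(\RR)$ contains a matrix $A$ whose entries are algebraically independent over $\QQ$ and for which $\Mad_A(m,n)$ has Hausdorff dimension $m$.
\end{theo}

Our last result concerns the group $D\subset\SL_k(\RR)$ of positive diagonal matrices, acting on the space $X_k=\SL_k(\RR)/\SL_k(\ZZ)$ of unimodular lattices. We call $g\in\SL_k(\RR)$, and also the lattice $g\ZZ^k$, \textit{generic} if every polynomial over $\QQ$ in the matrix entries which vanishes at $g$ vanishes on all of $\SL_k(\RR)$.

\begin{theo}\label{thmOrbit}
Let $k\geq3$, and let $U\subset\SL_k(\RR)$ be open and nonempty.
\begin{enumerate}
\item For every $\bb\in\RR^k\setminus\ZZ^k$ there is a generic $g\in U$ such that $|y_1\cdots y_k|$ is bounded away from zero for $\by\in g(\ZZ^k+\bb)$.
\item There is a generic $g\in U$ such that $x=g\ZZ^k$ and $Z=\overline{Dx}$ have the following properties. The set $Z$ is nowhere dense in $X_k$. The point $x$ lies on no closed orbit of a proper closed connected subgroup containing $D$. The set $Z\setminus Dx$ contains a generic lattice whose $D$-orbit is dense in $Z$.
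\end{enumerate}
\end{theo}

Margulis~\cite{Mar} conjectured that orbit closures of higher rank diagonalizable groups are homogeneous unless a rank one factor is present. Counterexamples were found by Maucourant~\cite{Mau} for proper subgroups of $D$ with $k\geq6$, by Shapira~\cite{Sha} for $D$ with $k=3$ (see also~\cite{LS}), and by Tomanov~\cite{To} on Hilbert modular spaces. Shapira's lattices come from rationally dependent pairs. Theorem~\ref{thmOrbit} shows that, for every $k\geq3$, the conjecture cannot be repaired by excluding proper subvarieties defined over $\QQ$. Nor can it be repaired by asking only that the points of $Z\setminus Dx$ lie on closed orbits of proper subgroups containing $D$.

Our starting point is the method of Einsiedler and Tseng~\cite{ET}. They follow the rational hyperplanes of a lattice along a diagonal flow. As a hyperplane becomes small, they place the affine lattice so that the cosets of this hyperplane avoid the origin. Since the flow preserves volume, this one move keeps all lattice points away from the origin for as long as the hyperplane stays small, and these protected periods cover the time axis. In the multiplicative problem time is multidimensional, and the regions protected by consecutive hyperplanes leave large gaps. We choose each new hyperplane so that what happens in the gap is a mirror image of something already under control.

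This reflection is a version of the folding lemma for continued fractions; see Mend\`es France~\cite{MF} and Shallit~\cite{Shal}. The paperfolding sequence also underlies the counterexample to the $t$-adic Littlewood conjecture in~\cite{ANL}, whose proof is different. Passing from rational to independent vectors through a chain of rational subspaces is an idea of Khintchine~\cite{Kh}, developed for diagonal actions by Weiss~\cite{We}.

Section~\ref{secBackground} sets up the language. Section~\ref{secExplicit} proves Theorem~\ref{thmExplicit} and can be read on its own. The general folding lemma and Theorem~\ref{thmShift} are proved in Section~\ref{secShift}, and the two remaining theorems in Sections~\ref{secMatrix} and~\ref{secOrbit}.

\section{Background}\label{secBackground}

We need two notions, protected affine lattices and flexible sets of matrices. We also use the mass distribution principle~\cite{Fa}: a set which carries a probability measure giving mass $O(\rho^\tau)$ to all small balls of radius $\rho$ has Hausdorff dimension at least $\tau$.

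\subsection{Affine lattices and rational hyperplanes}

An \textit{affine lattice} is a translate $Y=\Lambda+\bc$ of a lattice $\Lambda\subset\RR^k$, of any covolume. Put
\[
 N(Y)=\inf_{\by\in Y}|y_1\cdots y_k|,\qquad \delta_i(Y)=\inf_{\by\in Y}|y_i| .
\]
Since $\inf_{a\in D}\max_i|(a\by)_i|^k=|y_1\cdots y_k|$, we have $N(Y)>0$ exactly when the affine lattices $aY$, $a\in D$, all avoid a fixed neighborhood of the origin.

We call $Y$ \textit{protected} if $\Lambda\subset\QQ^k$ and no point of $Y$ has a zero coordinate. In that case the $i$-th coordinates of the points of $Y$ form a coset of a discrete subgroup of $\RR$. Hence $\delta_i(Y)>0$ for every $i$, and
\begin{equation}\label{eqProtected}
 N(Y)\geq\delta_1(Y)\cdots\delta_k(Y)>0 .
\end{equation}

This is the mechanism of~\cite{ET}, applied to the $k$ coordinate hyperplanes at once. Each of them is $\Lambda$-rational, and its cosets through points of $Y$ miss the origin. An element $a\in D$ divides the covolume of the $i$-th hyperplane by $a_i$ and multiplies the distance from the origin to these cosets by $a_i$, and some $a_i$ is at least $1$. The bound \eqref{eqProtected} deteriorates as the denominators of $\Lambda$ grow. Our task is to let them grow while $N(Y)$ stays bounded below.

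\subsection{Flexible sets and generic points}

Let $\be_1,\ldots,\be_k$ be the standard basis, and let $E_{ij}$ denote the matrix units. For $i\neq j$ put $u_{ij}(s)=I+sE_{ij}$. This map replaces $y_i$ by $y_i+sy_j$.

Let $G$ be $\SL_k(\RR)$ or $M_{m,n}(\RR)$. The \textit{elementary moves} with parameter $s$ are $g\mapsto u_{ij}(s)g$ in the first case and $A\mapsto A+sE_{ij}$ in the second. A point of $M_{m,n}(\RR)$ is \textit{generic} if its entries are algebraically independent over $\QQ$. A nonempty set $S\subset G$ is \textit{flexible} if, for every point of $S$ and every elementary move, there are arbitrarily small nonzero parameters for which the move takes this point into $S$.

\begin{lemm}\label{lemmBaire}
If $S$ is flexible, then the generic points of $\overline S$ form a residual subset of $\overline S$. Every neighborhood of a point of $S$ contains uncountably many of them.
\end{lemm}

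\begin{proof}
There is a finite list of elementary moves which, with suitable parameters $s_1,\ldots,s_\ell$, takes any point of $G$ to any other. For $\SL_k(\RR)$ this is Gaussian elimination. Let $P$ be a polynomial which does not vanish identically on $G$, let $g\in S$, and let $V$ be an open neighborhood of $g$. Applying the moves to $g$ and evaluating $P$ gives a nonzero polynomial in $s_1,\ldots,s_\ell$. All but finitely many values of $s_1$ leave a nonzero polynomial in the other variables. Choose such a value for which the first move lands in $S\cap V$, and continue in the same way. After $\ell$ moves we reach a point of $S\cap V$ where $P\neq0$.

Thus $\{P=0\}\cap\overline S$ is nowhere dense in $\overline S$. There are countably many $P$ with rational coefficients, and $\overline S$ has no isolated points. Baire's theorem gives both assertions.
\end{proof}

\section{Proof of Theorem~\ref{thmExplicit}}\label{secExplicit}

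The folding argument is simplest in this case, so we treat it first.

\subsection{The lower bound}

For $r\geq m$, let $\ba^{(r)}$ be obtained by keeping only the terms $1/Q_1,\ldots,1/Q_r$ in the series. A partial sum ending in $1/Q_j$ has exact denominator $Q_j$. Indeed, if $j>1$, its numerator over $Q_j$ is congruent to $1$ modulo $Q_j/Q_{j-1}$, and every prime factor of $Q_j$ divides $Q_j/Q_{j-1}$. So the coordinates of $\ba^{(r)}$ have exact denominators $Q_{r-m+1},\ldots,Q_r$, in some order.

Fix $r_0\geq m$ with $d\mid Q_{r_0-m+1}$. If $r\geq r_0$ and $d\nmid q$, then no coordinate of $q\ba^{(r)}$ is an integer. Therefore
\[
 M_r:=\sup_{q\in\ZZ\setminus d\ZZ}\Big(|q|\prod_{l=1}^m\|q\alpha^{(r)}_l\|\Big)^{-1}
\]
is finite. We claim that
\begin{equation}\label{eqRecursion}
 M_{r+1}\leq M_r+\frac2{Q_r}\qquad(r\geq r_0).
\end{equation}

Put $Q=Q_{r+1}$, and let $i\equiv r+1 \bmod m$ be the index of the coordinate that changes. Given $q\notin d\ZZ$, let $p$ be an integer nearest to $q\alpha_i^{(r+1)}$, and set
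\[
 x=q\alpha_i^{(r)}-p,\qquad y=\prod_{l\neq i}\|q\alpha_l^{(r)}\|,\qquad q'=q+Qx .
\]
Then $\|q\alpha_i^{(r+1)}\|=|x+q/Q|=|q'|/Q$. The number $x$ is a nonzero integer multiple of $1/Q_{r-m+1}$, so $q'$ is an integer congruent to $q$ modulo $Q_r$. Hence $d\nmid q'$, and $\|q'\alpha_l^{(r)}\|=\|q\alpha_l^{(r)}\|$ for every $l$. Since $Q|x|=|q'-q|\leq|q|+|q'|$, we obtain
\[
 \Big(|q|\prod_{l=1}^m\|q\alpha^{(r+1)}_l\|\Big)^{-1}=\frac{Q}{|qq'|\,y}\leq\frac1{|qx|\,y}+\frac1{|q'x|\,y}.
\]
Each term on the right is at most $M_r$, because $|x|\geq\|q\alpha_i^{(r)}\|=\|q'\alpha_i^{(r)}\|$. Moreover, one of $|q|,|q'|$ is at least $Q|x|/2$, and the corresponding term is at most
\[
 \frac2{Qx^2y}\leq\frac{2\,Q_{r-m+1}^2Q_{r-m+2}\cdots Q_r}{Q}\leq\frac{2Q_r^2}{Q}\leq\frac2{Q_r}.
\]
Here we used $Q_j^2Q_{j+1}\leq Q_{j+1}^2$ repeatedly. This proves \eqref{eqRecursion}.

Letting $r\to\infty$ with $q$ fixed, we conclude that
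\begin{equation}\label{eqExplicitBound}
 |q|\prod_{l=1}^m\|q\alpha_l\|\geq\Big(M_{r_0}+\sum_{r\geq r_0}\frac2{Q_r}\Big)^{-1}\qquad(q\notin d\ZZ).
\end{equation}

\subsection{Linear independence}

Let $\bh\in\ZZ^m$ have $h_i\neq0$, and put $H=\max_l|h_l|$. Let $r\geq2$ be least with $r\equiv i\bmod m$ and $Q_{r-1}\geq4H$. In the series for $\bh\cdot\ba$, the terms of index less than $r$ add up to an element of $Q_{r-1}^{-1}\ZZ$. The term of index $r$ is $h_i/Q_r$. The later terms contribute at most $2H/Q_{r+1}\leq1/(2Q_r)$ in absolute value. So the sum $R$ of the terms of index at least $r$ satisfies
\[
 \frac1{2Q_r}\leq|R|\leq\frac{2H}{Q_r}\leq\frac1{2Q_{r-1}} .
\]
It follows that $\|\bh\cdot\ba\|\geq1/(2Q_r)>0$. If $Q_{j+1}\leq Q_j^5$ for all $j$, then the minimality of $r$ gives $Q_r\leq\max(Q_1,4H)^{5^{m+1}}$, which proves the last statement of Remark~\ref{remDioph}.

\subsection{Dimension}

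Let $Q_1=2$ and $Q_{r+1}=t_rQ_r^3$, where $t_r$ is chosen uniformly at random among the integers in $[Q_r,2Q_r)$. Then $Q_r^4\leq Q_{r+1}\leq Q_r^5$. Let $\mu$ be the distribution of $\ba$.

Suppose that two such sequences $(Q_j)$ and $(Q_j')$ first differ at the index $r$. Then $Q_r\geq16$, $|Q_r-Q_r'|\geq8$, and $Q_r/2<Q_r'<2Q_r$. So $|1/Q_r-1/Q_r'|>4Q_r^{-2}$, while the later terms of either series add up to at most $32Q_r^{-4}\leq Q_r^{-2}$. The two vectors are therefore more than $Q_r^{-2}$ apart.

Consequently, if $r\geq2$ and $Q_{r+1}^{-2}<\rho\leq Q_r^{-2}$, every sequence whose vector is within $\rho$ of $\ba$ begins with $Q_1,\ldots,Q_r$. Hence
\[
 \mu(B(\ba,\rho))\leq Q_{r-1}^{-1}\leq Q_{r+1}^{-1/25}\leq\rho^{1/50}.
\]
The dimension is thus at least $1/50$, and Theorem~\ref{thmExplicit} is proved. \qed

\subsection{Proof of Corollary~\ref{corExample}}

Take $m=d=r_0=2$ and $Q_r=2^{3^{r-1}}$. Then $\ba^{(2)}=(\frac12,\frac18)$, so $M_2=16$, and $\sum_{r\geq2}2/Q_r<1$. The first inequality now follows from \eqref{eqExplicitBound}. For the second, apply the first to $2q+1$ and use $|2q+1|\leq3|q|$. \qed

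\section{Proof of Theorem~\ref{thmShift}}\label{secShift}

\subsection{The folding lemma}

The next lemma replaces one protecting hyperplane by a nearby one, at an arbitrarily small cost. The translation $t$ in its statement is needed only in Section~\ref{secMatrix}.

\begin{lemm}\label{lemmFold}
Let $Y=\Lambda+\bc$ be protected, let $i\neq j$, and let $0<\eta\leq\frac18$. There are a positive integer $T$ and infinitely many positive integers $Q$ such that $u_{ji}(Q)\Lambda=\Lambda$ and the following holds. For every $t\in\frac TQ\ZZ$ with $|t|\leq\eta\delta_i(Y)$, the affine lattice
\[
 Y'=u_{ij}(1/Q)Y+t\be_i
\]
has these two properties.
\begin{enumerate}
\item[(a)] It is protected, with $\delta_i(Y')\geq\delta_j(Y)/(2Q)$ and $\delta_l(Y')=\delta_l(Y)$ for $l\neq i$.
\item[(b)] For every $\by'\in Y'$ there is $\by^\circ\in Y$ with $y^\circ_l=y'_l$ for $l\neq i,j$ and
\[
 |y'_iy'_j|\geq(1-3\eta)\,|y^\circ_iy^\circ_j| .
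\]
In particular $N(Y')\geq(1-3\eta)N(Y)$.
\end{enumerate}
The same $T$ and $Q$ can be used for any finite family of protected translates of $\Lambda$.
\end{lemm}

\begin{proof}
Write $\delta_l=\delta_l(Y)$. As $\Lambda\subset\QQ^k$, there are positive integers $T$ and $L$ such that $T\be_j\in\Lambda$ and $L\Lambda\subset\ZZ^k$. By Dirichlet's theorem there are infinitely many positive integers $\nu$ with $T\|\nu Lc_i\|\leq\eta\delta_j$, and this can be achieved for finitely many translates simultaneously. Take $Q=\nu LT$, with $\nu$ so large that $\eta^2Q\delta_i\geq T$. The $i$-th coordinate of any vector of $Q\Lambda$ lies in $T\ZZ$. This gives $u_{ji}(Q)\Lambda=\Lambda$, and also
\begin{equation}\label{eqNearPeriod}
 \operatorname{dist}(Qy_i,T\ZZ)\leq\eta\delta_j\qquad\text{for all }\by\in Y .
\end{equation}

Let $\by'\in Y'$ be the image of $\by\in Y$. Write $x=y_i$ and $z=y_j=y_j'$, and put
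\[
 w=Qy'_i=z+Q(x+t).
\]
Let $z^\circ$ be an element of $z+T\ZZ$ of least absolute value. Replacing the $j$-th coordinate of $\by$ by $z^\circ$ gives a point $\by^\circ\in Y$, so $\delta_j\leq|z^\circ|\leq T$. By \eqref{eqNearPeriod} and the choice of $t$, the number $w$ is within $\eta\delta_j$ of $z+T\ZZ$. Hence
\begin{equation}\label{eqMin}
 \lambda:=\min(|w|,|z|)\geq(1-\eta)|z^\circ| .
\end{equation}
In particular $|y'_i|\geq\delta_j/(2Q)$. The other coordinates are unchanged and $u_{ij}(1/Q)\Lambda\subset\QQ^k$, so (a) holds.

For (b), note that $|y'_iy'_j|=|wz|/Q$ and
\[
 |w|+|z|\geq Q|x+t|\geq(1-\eta)Q|x| .
\]
If $\lambda\leq\eta Q|x|$, then $\max(|w|,|z|)\geq(1-2\eta)Q|x|$, and \eqref{eqMin} gives
\[
 |y'_iy'_j|\geq(1-2\eta)(1-\eta)|xz^\circ|\geq(1-3\eta)|xz^\circ| .
\]
If $\lambda>\eta Q|x|$, then $|y'_iy'_j|\geq\eta^2Qx^2\geq T|x|\geq|xz^\circ|$.
\end{proof}

\subsection{Keeping the shift fixed}

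Lemma~\ref{lemmFold} does not apply directly to the forms $q$ and $q\alpha_l-p_l-b_l$, since the first of them takes the value zero. When moving $\alpha_i$ we therefore replace $q$ by $(p_i+b_i)/\alpha_i$. The following weights are chosen so that this replacement costs almost nothing. Put
\[
 \rho=\tfrac14\min_l\|b_l\|,\qquad [x]=\min(|x|,\rho),\qquad
 \omega(q)=\begin{cases}|q|-\frac12,&q\neq0,\\ \rho,&q=0,\end{cases}
\]
and
\[
 F(\ba)=\inf_{q\in\ZZ,\ \bp\in\ZZ^m}\ \omega(q)\prod_{l=1}^m[q\alpha_l-p_l-b_l].
\]
If $F(\ba)>0$, then $\ba\in\Mad^{\bb}(m,1)$. As $F$ is an infimum of continuous functions, each set $\{F\geq c\}$ is closed.

Call $\ba\in\QQ^m\cap(1,2)^m$ \textit{admissible} if $b_l\notin\ZZ\alpha_l+\ZZ$ for every $l$. Admissible vectors have $F(\ba)>0$. They are dense in $(1,2)^m$, since no $b_l$ is an integer and we may use any large prime as a common denominator.

\begin{lemm}\label{lemmMove}
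Let $\ba$ be admissible, let $1\leq i\leq m$, and let $0<\eta\leq\frac18$. There are admissible vectors $\ba'\neq\ba$, arbitrarily close to $\ba$ and differing from it only in the $i$-th coordinate, with $F(\ba')\geq(1-4\eta)F(\ba)$.
\end{lemm}

\begin{proof}
For $(q,\bp)\in\ZZ^{m+1}$ put
\[
 x_l=q\alpha_l-p_l-b_l\quad(1\leq l\leq m),\qquad z=\frac{p_i+b_i}{\alpha_i}=q-\frac{x_i}{\alpha_i}.
\]
The points $(x_1,\ldots,x_m,z)$ form a protected affine lattice $Y\subset\RR^{m+1}$. Since $1<\alpha_i<2$, we have $|z|\geq2\rho$ and $|z|+|x_i|\geq|q|$. We claim that
\begin{equation}\label{eqCompare}
 |x_iz|\geq\omega(q)[x_i].
\end{equation}
For $q=0$ this follows from $|z|\geq2\rho$. If $q\neq0$ and $|x_i|\leq\frac12$, then $|z|\geq\omega(q)$. If $q\neq0$ and $|x_i|>\frac12$, then $|x_i|$ and $|z|$ are both at least $2\rho$ and one of them is at least $|q|/2$, so $|x_iz|\geq\rho|q|$. This proves \eqref{eqCompare}. Consequently
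\begin{equation}\label{eqOld}
 |x_iz|\prod_{l\neq i}[x_l]\geq F(\ba)\qquad\text{on }Y .
\end{equation}

Apply Lemma~\ref{lemmFold} with $j=m+1$, $t=0$, and $Q$ large. The new $i$-th coordinate is
\[
 x_i+\frac zQ=\theta x',\qquad\text{where}\quad \theta=1-\frac1{Q\alpha_i},\quad \alpha_i'=\frac{\alpha_i}{\theta},\quad x'=q\alpha_i'-p_i-b_i .
\]
Let $\ba'$ be $\ba$ with $\alpha_i$ replaced by $\alpha_i'$. Then $\ba'\neq\ba$, and $\ba'\to\ba$ as $Q\to\infty$. By part (a) of the lemma, $x'$ never vanishes, so $\ba'$ is admissible for large $Q$. Part (b), together with \eqref{eqOld} and $0<\theta<1$, gives
\begin{equation}\label{eqNew}
 |x'z|\prod_{l\neq i}[x_l]\geq(1-3\eta)F(\ba)\qquad\text{for all }(q,\bp).
\end{equation}

It remains to show that $\omega(q)[x']\prod_{l\neq i}[x_l]\geq(1-4\eta)F(\ba)$ for all $(q,\bp)$. Take $Q$ so large that $1/\theta\leq1+\eta/2$ and $4|\alpha_i'-\alpha_i|\leq\eta^2\delta_i(Y)$. There are three cases.

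If $|x'|\geq\rho$, then $[x']\geq[x_i]$, and the bound follows from the definition of $F(\ba)$.

If $|q|\leq4/\eta$, then $|x'-x_i|\leq\eta|x_i|$. So $[x']\geq(1-\eta)[x_i]$, and the bound follows in the same way.

If $|x'|<\rho$ and $|q|>4/\eta$, then $[x']=|x'|$ and
\[
 |z|=\frac{|q\alpha_i'-x'|}{\alpha_i}\leq\Big(1+\frac\eta2\Big)|q|+1\leq(1+\eta)\,\omega(q).
\]
The bound now follows from \eqref{eqNew}, as $(1-3\eta)/(1+\eta)\geq1-4\eta$.
\end{proof}

\subsection{Passing to the limit}

Translating $\ba$ by an integer vector affects neither of the properties in Theorem~\ref{thmShift}. We may therefore assume that the given open set meets $(1,2)^m$, so that it contains an admissible vector $\ba_0$. Put $c=F(\ba_0)/2$, and let $S$ be the set of admissible vectors with $F>c$. By Lemma~\ref{lemmMove}, $S$ is flexible. We have $F\geq c$ on $\overline S$. By Lemma~\ref{lemmBaire}, every neighborhood of $\ba_0$ contains uncountably many points of $\overline S$ with algebraically independent coordinates. This proves Theorem~\ref{thmShift}. \qed

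\section{Proof of Theorem~\ref{thmMatrix}}\label{secMatrix}

We now use the translations allowed in Lemma~\ref{lemmFold}. Let $\bz_0=(\frac12,\ldots,\frac12)\in\RR^n$. For $A\in M_{m,n}(\RR)$ and $\bc\in\RR^m$ put
\[
 Y(A,\bc)=\{(A\bz+\bp+\bc,\ \bz)\mid \bp\in\ZZ^m,\ \bz\in\ZZ^n+\bz_0\}.
\]
Then $\delta_{m+j}(Y(A,\bc))=\frac12$ for $1\leq j\leq n$, and
\[
 u_{i,m+j}(s)Y(A,\bc)+t\be_i=Y(A+sE_{ij},\ \bc+t\be_i).
\]
Since $|q+\frac12|\leq\frac32\max(|q|,1)$, the inequality $N(Y(A,\bc))>0$ implies that $-A\bz_0-\bc\in\Mad_A(m,n)$. So it suffices to find a generic $A$ for which this inequality holds on a set of vectors $\bc$ of dimension $m$.

\subsection{The construction}

Choose a rational matrix $A_0$ in the given open set, and a vector $\bc_0$ with irrational coordinates. Then $Y(A_0,\bc_0)$ is protected. Put $C_0=\{\bc_0\}$ and $\eta_r=2^{-r-2}$. Let $(i_r,j_r)_{r\geq1}$ run through all positions of the matrix with period $mn$. We say that $r'$ \textit{follows} $r$ if $r'$ is the least index greater than $r$ with $i_{r'}=i_r$.

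Suppose that we have a matrix $A_{r-1}$ and a finite set $C_{r-1}$ such that $Y(A_{r-1},\bc)$ is protected for all $\bc\in C_{r-1}$. Put
\[
 \ell_r=\begin{cases}\eta_r/(4Q_{\bar r}),&\text{if $r$ follows $\bar r$},\\ \eta_r\,\delta_{i_r}(Y(A_0,\bc_0)),&\text{if $r$ follows no index}.\end{cases}
\]
By part (a) of Lemma~\ref{lemmFold}, applied at the earlier steps, $\ell_r\leq\eta_r\delta_{i_r}(Y(A_{r-1},\bc))$ for all $\bc\in C_{r-1}$. Apply the lemma to this finite family, with the indices $i_r,m+j_r$ and with $\eta=\eta_r$. It gives $T_r$ and infinitely many choices of $Q_r$. Writing $\sigma_r=T_r/Q_r$, we choose $Q_r$ larger than its predecessors and such that
\begin{equation}\label{eqGrowth}
 Q_r\geq2^{r^2},\qquad \ell_r/\sigma_r\geq Q_r^{1-1/r}.
\end{equation}
Then we set
\[
 I_r=\sigma_r\ZZ\cap[0,\ell_r],\qquad A_r=A_{r-1}+Q_r^{-1}E_{i_rj_r},\qquad C_r=C_{r-1}+I_r\be_{i_r}.
\]

The matrices $A_r$ converge to a matrix $A$, which we make generic as follows. Enumerate the nonzero polynomials over $\QQ$ in $mn$ variables as $P_1,P_2,\ldots$, and let $V_0$ be a closed ball around $A_0$ inside the given open set. During the $\nu$-th block of $mn$ steps, take the $Q_r$ so large that $A_r$ stays in the interior of $V_{\nu-1}$. As in the proof of Lemma~\ref{lemmBaire}, avoiding finitely many further values of each $Q_r$ ensures that $P_\nu(A_{\nu mn})\neq0$. Now choose a closed ball $V_\nu\subset V_{\nu-1}$ around $A_{\nu mn}$ on which $P_\nu$ has no zero. The limit $A$ lies in every $V_\nu$.

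By part (b) of Lemma~\ref{lemmFold}, for all $r$ and all $\bc\in C_r$ we have
\[
 N(Y(A_r,\bc))\geq\kappa:=N(Y(A_0,\bc_0))\prod_{l\geq1}(1-3\eta_l)>0 .
\]
The condition $N(Y(A,\bc))\geq\kappa$ is closed in $(A,\bc)$. It therefore holds for our limit $A$ and all $\bc\in\bc_0+K_1\times\cdots\times K_m$, where
\[
 K_i=\Big\{\sum_{r:\,i_r=i}t_r\ \Big|\ t_r\in I_r\Big\}.
\]

\subsection{The dimension of the set of shifts}

Fix $i$ and $0<\tau<1$, and consider only indices $r$ with $i_r=i$. Let $\mu_i$ be the distribution of $\sum t_r$ when the $t_r\in I_r$ are independent and uniform. Fixing the terms up to the index $r$ defines a \textit{piece of level $r$} of $K_i$. The later terms add up to at most $1/(16Q_r)\leq\sigma_r/2$, and $\sigma_r$ decreases along our indices. So distinct pieces of level $r$ are at least $\sigma_r/2$ apart. By \eqref{eqGrowth}, each has measure at most $Q_r^{-1+1/r}$.

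Let $r'$ follow $r$, and let $J$ be an interval with $\sigma_{r'}/2\leq|J|<\sigma_r/2$. Then $J$ meets at most one piece of level $r$. That piece consists of at least $\ell_{r'}/\sigma_{r'}$ pieces of level $r'$, of which $J$ meets at most $|J|/\sigma_{r'}+2\leq5|J|/\sigma_{r'}$. Hence
\[
 \mu_i(J)\leq Q_r^{-1+1/r}\min\Big(1,\frac{5|J|}{\ell_{r'}}\Big)\leq Q_r^{-1+1/r}\Big(\frac{5|J|}{\ell_{r'}}\Big)^{\tau}.
\]
Since $r'\leq r+mn$, we have $\ell_{r'}^{-1}=2^{r'+4}Q_r\leq2^{mn+4}Q_r^{1+1/r}$. So $\mu_i(J)\leq|J|^\tau$ once $r$ is large. The measure $\mu_1\times\cdots\times\mu_m$ now shows that $K_1\times\cdots\times K_m$ has dimension at least $m\tau$. Letting $\tau\to1$ proves Theorem~\ref{thmMatrix}. \qed

\section{Proof of Theorem~\ref{thmOrbit}}\label{secOrbit}

\subsection{Products of affine forms}

Let $\bb\notin\ZZ^k$. We first check that the matrices $g\in\SL_k(\QQ)$ for which $g(\ZZ^k+\bb)$ is protected are dense in $\SL_k(\RR)$. Every nonempty open cone in $\RR^k$ contains a basis of $\ZZ^k$: extend a primitive vector of the cone to a basis, and add a large multiple of it to the other basis vectors. Some vector $\bh$ of such a basis has $\bh\cdot\bb\notin\ZZ$, and then the linear form defined by $\bh$ has no zero on $\ZZ^k+\bb$. We can thus approximate the rows of any element of $\SL_k(\RR)$ by rational multiples of such vectors, and rescale one row to make the determinant $1$.

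Choose such a matrix $g_0\in U$. Put $c=\frac12N(g_0(\ZZ^k+\bb))>0$ and
\[
 S=\{g\in\SL_k(\QQ)\mid g(\ZZ^k+\bb)\text{ is protected and }N(g(\ZZ^k+\bb))>c\}.
\]
By Lemma~\ref{lemmFold} with $t=0$, the set $S$ is flexible. Every $g\in\overline S$ satisfies $N(g(\ZZ^k+\bb))\geq c$, so Lemma~\ref{lemmBaire} proves part (1).

\subsection{The orbit closure}

For part (2) we use the same set $S$, with $\bb=\frac12\be_1$.

First, $\overline{Dg\ZZ^k}$ is nowhere dense for every $g\in\overline S$. Indeed, the stabilizer $\Gamma$ of $\ZZ^k+\bb$ in $\SL_k(\ZZ)$ has finite index. The set
\[
 \{g\Gamma\mid N(g(\ZZ^k+\bb))\geq c\}\subset\SL_k(\RR)/\Gamma
\]
is closed and $D$-invariant, and it does not contain the identity coset. By Moore's theorem~\cite{Mo}, $D$ acts ergodically on $\SL_k(\RR)/\Gamma$, so this set is null. Its image under the finite covering $\SL_k(\RR)/\Gamma\to X_k$ is closed and null, and contains $Dg\ZZ^k$.

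Next we show that the orbit returns to a mirror image of its starting point. Let
\[
 w(y_1,y_2,y_3,\ldots,y_k)=(y_2,-y_1,y_3,\ldots,y_k),\qquad a_Q=\operatorname{diag}(Q,Q^{-1},1,\ldots,1).
\]
A direct computation gives
\begin{equation}\label{eqMirror}
 a_Q\,u_{12}(1/Q)\,u_{21}(-Q)=w\,u_{12}(-1/Q).
\end{equation}
Fix a metric on $X_k$. For $\nu\in\NN$, let $O_\nu$ be the set of $g\in\overline S$ such that some point of $Dg\ZZ^k$ is at distance less than $1/\nu$ from $wg\ZZ^k$. This set is open in $\overline S$. To see that it is dense, let $g\in S$. Lemma~\ref{lemmFold} provides arbitrarily large $Q$ such that $g'=u_{12}(1/Q)g$ lies in $S$ and $u_{21}(-Q)$ preserves $g\ZZ^k$. By \eqref{eqMirror},
\[
 a_Qg'\ZZ^k=w\,u_{12}(-1/Q)\,g\ZZ^k .
\]
As $Q\to\infty$, both this lattice and $wg'\ZZ^k$ tend to $wg\ZZ^k$. So $g'\in O_\nu$ for large $Q$, and $g'\to g$.

By Lemma~\ref{lemmBaire} and Baire's theorem there is a generic $g\in U\cap\bigcap_\nu O_\nu$. Put $x=g\ZZ^k$ and $Z=\overline{Dx}$. Then $wx$ is a generic lattice in $Z$. Since $w$ normalizes $D$, we have $wZ=\overline{Dwx}\subset Z$. As $w^4=I$, it follows that $\overline{Dwx}=Z$.

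\subsection{Stabilizers}

It remains to show that $wx\notin Dx$ and that $x$ lies on no proper closed orbit of the stated kind. Both facts follow from the next lemma.

\begin{lemm}\label{lemmStab}
If $g$ is generic and $\gamma\in\SL_k(\ZZ)$ is not scalar, then no entry of $g\gamma g^{-1}$ is zero.
\end{lemm}

\begin{proof}
On $\SL_k(\RR)$, the $(i,j)$ entry of $g\gamma g^{-1}$ is a polynomial over $\QQ$ in the entries of $g$. So it suffices to find one basis $\bv_1,\ldots,\bv_k$ of determinant $1$ in which $\gamma\bv_j$ has nonzero $i$-th coordinate. Let $\bv_j$ be a nonzero vector which is not an eigenvector of $\gamma$. If $i\neq j$, take $\bv_i=\gamma\bv_j$. If $i=j$, take $\gamma\bv_j-\bv_j$ as a second basis vector. Since $k\geq3$, the basis can be completed with determinant $1$.
\end{proof}

If $wx=ax$ with $a\in D$, then $a^{-1}w$ is a nonscalar element of $g\SL_k(\ZZ)g^{-1}$ with a zero entry. This contradicts Lemma~\ref{lemmStab}. Hence $wx\in Z\setminus Dx$, and in particular $Dx$ is not closed.

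Finally, let $H$ be a proper closed connected subgroup containing $D$. Its Lie algebra $\mathfrak h$ is spanned by the diagonal matrices of trace zero and by some, but not all, of the $E_{ij}$ with $i\neq j$. Since $E_{ij}E_{jl}=[E_{ij},E_{jl}]$ for $i\neq l$, the space $\mathfrak h+\RR I$ is closed under multiplication, and so it contains $H$. Every element of $H$ therefore has a zero entry. By Lemma~\ref{lemmStab}, the stabilizer $H_x$ is contained in $\{\pm I\}$. If $Hx$ were closed, the orbit map $H/H_x\to Hx$ would be a homeomorphism, and $Dx$ would be closed as well. This contradiction completes the proof of Theorem~\ref{thmOrbit}. \qed

\section{Conclusion}

Neither linear nor algebraic independence implies Cassels' property \eqref{eqCassels}, and a polynomial Diophantine condition does not imply it either. By Theorem~\ref{thmShift}, the only shifts for which a Littlewood-type statement can hold for all independent vectors are those with an integer coordinate. These shifts, which include the one in Littlewood's conjecture itself, are out of reach of our method: if $b_i$ is an integer, then the form $q\alpha_i-p_i-b_i$ has nontrivial zeros for every rational $\alpha_i$, so there is no protected affine lattice to start from.

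Two further questions remain. The first is the Hausdorff dimension of the set of independent pairs which violate \eqref{eqCassels}; we have shown only that it is positive. The second is whether $\Mad_A(2,1)$ can be winning for such a pair, as the corresponding set for the supremum norm always is~\cite{ET}.

\end{document}
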